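\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\claim}[2]{\par\medskip\noindent(#1)\quad{\sl #2}\par\medskip}
\newcommand{\del}{\backslash}

\title{\bf COLORING GRAPHS WITH NO $K_t$ MINOR\\ AND NO DENSE MINOR}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hadwiger conjectured that graphs with no $K_t$ minor are $(t-1)$-colorable.
We prove for all $t\ge7$ and $d\ge t-2$ that $t+d-5$ colors suffice for a graph
with no $K_t$ minor whose minors all have average degree less than $2d$.
With the known edge bounds this gives $2t-7$ colors for $7\le t\le10$, and
$19$ colors for $t=11$.
\end{abstract}

\section{Introduction}

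All graphs are finite and simple; parallel edges created by a contraction are
removed. We write $N(v)$ both for the set of neighbors of $v$ and for the graph
it induces, $d(v)$ for its size, and $\alpha$ for the largest size of a stable
set. Our starting point is a conjecture of Hadwiger~\cite{Had}.

\begin{conjecture}\label{con:had}
Every graph with no $K_t$ minor is $(t-1)$-colorable.
\end{conjecture}

It holds for $t\le6$~\cite{RST} and is open for $t=7$. Counterexamples for large
$t$ were announced recently~\cite{OAI}, and Norin and Steiner~\cite{NS} showed
that $O(t)$ colors always suffice.

One line of attack is to describe the highly connected graphs with no $K_t$ minor.
J\o rgensen~\cite{Jor} conjectured that for $t=6$ the $6$-connected ones become
planar when one vertex is deleted. Kawarabayashi, Norin, Thomas and
Wollan~\cite{KNTW} proved this for large graphs, and the analogue for large
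$7$-connected graphs with no $K_7$ minor appears in~\cite{Seven}. Such theorems
say nothing about a minimal counterexample of moderate size, and so they do not
bound the chromatic number.

For small $t$ the bounds come from counting edges. Rolek and Song~\cite{RS},
extending work of Albar and Gon\c calves~\cite{AG}, showed that $2t-6$ colors
suffice for $t=7,8,9$, and for every $t\ge5$ for which a conjectural statement on
Mader's edge bound holds. Minimal counterexamples to $7$-colorability for $t=7$
were studied in~\cite{RST7}. Six colors suffice if $K_7$ minus an edge is
excluded~\cite{Erg,KS}. We prove the following inequality between chromatic
number, clique minors and density.

\begin{theorem}\label{thm:main}
Let $t\ge7$ and $d\ge t-2$ be integers. If $G$ has no $K_t$ minor and every
non-null minor of $G$ has average degree less than $2d$, then $G$ is
$(t+d-5)$-colorable.
\end{theorem}

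Greedy coloring gives only $2d$ colors. To apply the theorem we recall the known
edge bounds, due to Mader~\cite{Mad}, J\o rgensen~\cite{Jor}, Song and
Thomas~\cite{ST}, Zhu~\cite{Zhu} and Song~\cite{Song}, respectively. The last two
are needed only for Corollary~\ref{cor:small}.

\begin{theorem}\label{thm:edges}
For $t=7,8,9,10,11$, a non-null graph with no $K_t$ minor has average degree less
than $10,12,14,16,26$, respectively. Moreover, a graph on $n\ge7$ vertices with
no $K_7$ minor has at most $5n-15$ edges.
\end{theorem}

\begin{corollary}\label{cor:small}
For $7\le t\le10$ every graph with no $K_t$ minor is $(2t-7)$-colorable. Every
graph with no $K_{11}$ minor is $19$-colorable.
\end{corollary}

These results fall short of the conjectures that motivate them. We do not settle
J\o rgensen's conjecture or any open case of Conjecture~\ref{con:had}; at $t=7$ we
miss by one color. For very large $t$ the theorem says nothing beyond~\cite{NS}
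unless $d$ is linear in $t$.

The proof goes as follows. A graph is {\em $k$-minimal} if it is not
$k$-colorable but all its proper minors are. In Section~\ref{sec:kempe} we turn
Kempe chains at a vertex of a $k$-minimal graph into minors, following the method
of Rolek and Song~\cite{RS}. For $t\ge8$ a single vertex of small degree then
suffices, as we show in Section~\ref{sec:large}.

For $t=7$ it does not: the method fails at a vertex whose neighborhood consists
of three disjoint triangles. In Sections~\ref{sec:nine} and~\ref{sec:deg} we show
that, apart from vertices in $K_5$ subgraphs, every vertex of degree less than ten
has a neighborhood close to this one. Such a vertex is incident with edges that
lie in only two triangles, and contracting one of these increases $|E|-5|V|$.
In Section~\ref{sec:count} we make many such contractions at once and exceed
Mader's bound. That section uses the following two theorems, the first due to
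Mader~\cite{MadCon}, the second to Kawarabayashi, Luo, Niu and Zhang~\cite{KLNZ}
(see also~\cite{KT}).

\begin{theorem}\label{thm:conn}
Every $7$-minimal graph is $7$-connected.
\end{theorem}

\begin{theorem}\label{thm:three}
If a $7$-connected graph has three $K_5$ subgraphs whose union has at least $12$
vertices, then it has a $K_7$ minor.
\end{theorem}

We also use the Ramsey numbers $R(3,3)=6$ and $R(3,4)=9$.

\section{Kempe chains and rooted minors}\label{sec:kempe}

The first lemma goes back to Dirac~\cite{Dir}.

\begin{lemma}\label{lem:dirac}
Let $G$ be $k$-minimal and let $J\subseteq V(G)$ be nonempty. For $v\in J$ let
$S_v\subseteq N(v)-J$ be nonempty stable sets, pairwise disjoint. Then $G\del J$
has a $k$-coloring in which every $S_v$ is monochromatic. If $J=\{v\}$, we may
also require that the color of $S_v$ appears nowhere else on $N(v)$. In
particular, $\alpha(N(v))\le d(v)-k+1$ for every vertex $v$.
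\end{lemma}

\begin{proof}
Contract each set $S_v\cup\{v\}$ and color the resulting minor. For the last
assertion, all $k$ colors must appear on $N(v)$ in any $k$-coloring of $G\del v$.
\end{proof}

Let $F$ and $H$ be graphs with $V(F)\subseteq V(H)$; call the vertices of $F$
{\em roots}. An {\em $F$-scheme} in $H$ consists of a proper coloring of $H$ with
color set $V(F)$, in which each root $r$ has color $r$, and for each $ab\in E(F)$
a path $P_{ab}$ from $a$ to $b$ that uses only the colors $a,b$. We say that $F$
is {\em contractible} if every graph with an $F$-scheme has disjoint connected
sets $B_r\ni r$ $(r\in V(F))$ such that $B_a$ is adjacent to $B_b$ for all
$ab\in E(F)$. The notion is due to K\"undgen, Pelsmajer and
Ramamurthi~\cite{KPR}. Kriesell and Mohr~\cite{KM}, who call it property~$(*)$,
proved the following.

\begin{theorem}\label{thm:km}
Cycles are contractible, and so are graphs on five vertices with at most six
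edges. A graph is contractible if all its components are, or if it becomes
contractible when a vertex of degree one is deleted.
\end{theorem}

We claim no credit for the next theorem. We recall it, with the matroid argument
below, from unpublished notes on Hadwiger's conjecture that we believe are due to
Erginsoy. Having no reference to give, we include the proof.

\begin{theorem}\label{thm:bip}
Every bipartite graph is contractible.
\end{theorem}

\begin{proof}
Let $F$ have bipartition $(A,B)$, and let $H$ have an $F$-scheme. We use induction
on $|V(H)|$. If every vertex is a root, then each $P_{ab}$ is an edge and we are
done. Let $A^*$ and $B^*$ be the sets of non-roots with color in $A$ and $B$,
respectively. By symmetry we may assume that $|B^*|\ge|A^*|$, so that
$B^*\ne\emptyset$.

For $a\in A$ define a multigraph $M_a$ whose vertices are the vertices of color
$a$ and whose edge set is $B^*$. If $x\in B^*$ has color $b$ and lies on a path
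$P_{ab}$, then the edge $x$ joins the two neighbors of $x$ on that path;
otherwise it is a loop. Let $r_a$ be the rank function of the cycle matroid of
$M_a$. Then $\sum_a r_a(B^*)\le|A^*|\le|B^*|$. Choose a minimal nonempty set
$Y\subseteq B^*$ with $\sum_a r_a(Y)\le|Y|$.

By the matroid union theorem~\cite{Oxl}, the largest total size of disjoint sets
$Y_a\subseteq Y$, with $Y_a$ a forest in $M_a$, is
\[
\min_{Y'\subseteq Y}\Bigl(|Y-Y'|+\sum_a r_a(Y')\Bigr).
\]
By the choice of $Y$ the minimum is $\sum_a r_a(Y)$. So we can choose the sets
$Y_a$ so that the edge sets $Y_a$ and $Y$ have the same components in $M_a$.

The vertices of such a component, together with its edges in $Y_a$, form a
connected set in $H$. Contract each of these sets to a vertex of color $a$, and
delete the remaining vertices of $Y$. If $x\in Y$ lies on $P_{ab}$, then its two
neighbors on that path have been identified. Hence $P_{ab}$ becomes a walk from
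$a$ to $b$ with alternating colors $a,b$. Delete all edges that are on none of
these walks. The result is a smaller minor of $H$ with an $F$-scheme, and the
theorem follows by induction.
\end{proof}

Let $N$ be a graph and $R\subseteq V(N)$. A {\em reduction of $N$ to $R$} is a
graph on $R$ obtained by treating each vertex outside $R$ in one of two ways: it
is deleted, or it is contracted into a neighbor in $R$. Given a coloring of
$G\del v$, a neighbor of $v$ is {\em single} if no other neighbor of $v$ has its
color.

\begin{lemma}\label{lem:kempe}
Let $G$ be $k$-minimal, let $G\del v$ be $k$-colored, let $R$ be a set of single
neighbors of $v$, and let $N'$ be a reduction of $N(v)$ to $R$. Suppose that
either
\begin{itemize}
\item[\rm(i)] the complement of $N'$ is contractible and $p=|R|$, or
\item[\rm(ii)] $N'$ has two disjoint cliques of total size $q$, and
$p=\lfloor(|R|+q)/2\rfloor$.
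\end{itemize}
Then $G\del v$ has $p$ disjoint, pairwise adjacent, connected sets, each meeting
$R$, and none containing a vertex that was deleted in forming $N'$. In
particular, $G$ has a $K_{p+1}$ minor.
\end{lemma}

\begin{proof}
Let $H$ be the subgraph of $G\del v$ induced by the colors that appear on $R$. It
contains no vertex of $N(v)-R$. Any two vertices of $R$ are joined by a path in
their two colors, for otherwise exchanging these colors on one component would
free a color for $v$. So $H$ has an $F$-scheme for every graph $F$ on $R$.

In case (i) let $F$ be the complement of $N'$. Take the sets $B_r$, and add to
$B_r$ the vertices that were contracted into $r$.

In case (ii) choose $p-q$ disjoint pairs among the vertices outside the two
cliques. Let $F$ be a complete bipartite graph on $R$ with the two cliques on
opposite sides and with each pair split between the sides. Take the sets $B_r$
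from Theorem~\ref{thm:bip}, enlarge them as before, and unite the two sets of
each pair. Each united set is connected and is adjacent to all the others.
\end{proof}

A graph on six vertices is {\em rich} if it is covered by two cliques, or has at
least nine edges, or has a vertex of degree at least four whose deletion leaves
at least four edges.

\begin{lemma}\label{lem:rich}
The complement of a rich graph is contractible.
\end{lemma}

\begin{proof}
In the first case it is bipartite. In the other cases it is $2$-regular, or it has
a vertex of degree at most one whose deletion leaves at most six edges. Apply
Theorem~\ref{thm:bip} or~\ref{thm:km}.
\end{proof}

In a graph with $\alpha\le2$ the non-neighbors of a vertex form a clique. Thus a
vertex outside an induced $5$-cycle has three consecutive neighbors on it. We use
both facts often.

\begin{lemma}\label{lem:six}
Let $M$ be a graph on six vertices with $\alpha(M)\le2$.
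\begin{itemize}
\item[\rm(i)] Suppose that $M$ is not covered by two cliques, or that $M$ has no
$K_4$ subgraph and is covered by two triangles $A,B$ such that every vertex of
$A$ has a neighbor in $B$. Then $M$ has two nonadjacent vertices such that some
reduction of $M$ to the other four is $K_4$.
\item[\rm(ii)] If $M$ is a proper induced subgraph of a graph $N$ with
$\alpha(N)\le2$, then $N$ has a rich reduction to $V(M)$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose first that $M$ is not covered by two cliques. Its complement is
triangle-free and not bipartite, so $M$ has an induced cycle $z_1z_2z_3z_4z_5$.
We may assume that the sixth vertex is adjacent to $z_1,z_2,z_3$. Contracting
$z_1$ and $z_4$ into $z_5$ gives $K_4$. Also $M$ has at least eight edges. For a
vertex $u$ of $N$ outside $M$, the non-neighbors of $u$ in $M$ form a clique, so
its neighbors in $M$ do not. Hence contracting $u$ into a suitable neighbor adds
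a ninth edge. This proves (ii) and the first case of (i).

Now let $A=\{a_1,a_2,a_3\}$ and $B=\{b_1,b_2,b_3\}$ be as in (i). If $b_1$ is
adjacent to $a_1$ and $a_2$, then it is not adjacent to $a_3$, and we may assume
that $a_3b_2$ is an edge. Contract $a_3$ into $b_2$ and $b_1$ into $b_3$. If no
vertex of $B$ has two neighbors in $A$, we may assume that the edges between $A$
and $B$ are $a_1b_1,a_2b_2,a_3b_3$. Contract $a_1$ into $b_1$ and $b_2$ into $a_2$.
\end{proof}

\section{One vertex of small degree}\label{sec:large}

In this section we prove Theorem~\ref{thm:main} for $t\ge8$. We need two facts
about small graphs.

\begin{lemma}\label{lem:eight}
A graph on eight vertices with $\alpha\le2$ has two disjoint triangles.
\end{lemma}

\begin{proof}
It has a triangle $abc$. We may assume that the other five vertices are
triangle-free, so they induce a cycle $z_1z_2z_3z_4z_5$. Let $a$ be adjacent to
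$z_1,z_2,z_3$. If $b$ and $c$ have a common neighbor $z_i\ne z_2$, take $bcz_i$
and one of $az_1z_2$, $az_2z_3$. Otherwise one of $b,c$ is adjacent to $z_3,z_4$
and the other to $z_5,z_1$.
\end{proof}

\begin{lemma}\label{lem:eleven}
A graph $N$ on eleven vertices with $\alpha(N)=3$ has a stable triple $S$ and a
reduction to $V(N)-S$ with two disjoint cliques of total size at least six.
\end{lemma}

\begin{proof}
Any four vertices span an edge, so a $K_4$ in the reduction suffices. Let
$S=\{s_1,s_2,s_3\}$ be stable, chosen with a common neighbor if possible, and let
$R=V(N)-S$. Every vertex of $R$ has a neighbor in $S$. The set $P_i$ of vertices
whose only neighbor in $S$ is $s_i$ is a clique. We may assume that $|P_i|\le3$.

\claim{1}{It suffices to find a common neighbor $r$ of $s_1,s_2$ such that
contracting $s_3$ yields a triangle $T\subseteq R-\{r\}$ that includes $P_3$ or is
disjoint from it.}

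Indeed, contracting $s_1,s_2$ into $r$ makes $r$ adjacent to the rest of $R-P_3$.
If $T\cap P_3=\emptyset$ we get a $K_4$. Otherwise the four vertices of
$R-T-\{r\}$ span an edge, which forms a second triangle with $r$. This proves (1).
Note that contracting $s_3$ can turn any three of its neighbors that span an edge
into a triangle.

Suppose that $S$ has a common neighbor $r$. We may assume that $R-\{r\}$ is
triangle-free, since contracting $S$ into $r$ makes $r$ adjacent to all of it.
Thus $|P_i|\le2$, and we may assume that $s_3$ has at least three neighbors in
$R-\{r\}$. If two of them are adjacent, we can choose $T$ among them as in (1).
Otherwise they form a stable triple $X$, and $|P_3|\le1$. Each of the other four
vertices of $R-\{r\}$ has a neighbor in $X$. If each has exactly one, then two have
the same one; they are adjacent because $\alpha(N)=3$, giving a triangle. So some
vertex $y$ has two neighbors $x,x'\in X$. Contract $s_3$ into $x$ and take
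$T=\{x,x',y\}$.

Now suppose that no stable triple has a common neighbor. If
$R=P_1\cup P_2\cup P_3$, take the two largest sets $P_i$. Otherwise we may assume
that some $r$ is adjacent to $s_1,s_2$, and so not to $s_3$. If $s_3$ has at least
three neighbors, let $T$ consist of three of them, including $P_3$. They span an
edge, so (1) applies. Otherwise $s_3$ has six non-neighbors in $R$, inducing a
graph with $\alpha\le2$. Either these are covered by two cliques, or
Lemma~\ref{lem:six}(i) gives a nonadjacent pair that, together with $s_3$, can
replace $S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $t\ge8$]
For $t=8,9$ we may assume that $d=t-2$, by Theorem~\ref{thm:edges}. Let $k=t+d-5$,
and suppose that $G$ is a $k$-minimal counterexample. Let $v$ have degree
$D\le2d-1$, and put $N=N(v)$ and $a=\alpha(N)$. Since $D\ge k\ge t-1$, the graph
$N$ is not complete, so $a\ge2$.

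For a maximum stable set $S$ of $N$, to be specified below, color $G\del v$ as in
Lemma~\ref{lem:dirac}. The other $k-1$ colors all appear on the $D-a$ vertices of
$N\del S$. So the number $m$ of single vertices satisfies
\[
m\ \ge\ 2(k-1)-(D-a)\ \ge\ 2t-11+a.
\]
By Lemma~\ref{lem:kempe}(ii) we get a $K_t$ minor if some reduction to the single
vertices has two disjoint cliques of total size $q\ge9-a$.

{\em Suppose that $a=2$.} If $N$ is a disjoint union of two cliques, take
$q=m\ge7$. Otherwise choose $S$ with a common neighbor $z\in N$. Then
$Z=S\cup\{z\}$ is connected and is adjacent to $v$ and to every vertex of
$N\del Z$. Let $R$ be a set of $2t-10$ single vertices other than $z$, and apply
Lemma~\ref{lem:kempe} with $Z$ deleted. For $t=8$ we have $|R|=6$ and
$|N\del Z|\ge7$, because $D\ge k+1$; use Lemmas~\ref{lem:six}(ii)
and~\ref{lem:rich}. For $t\ge9$ use Lemma~\ref{lem:eight}. In both cases we
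obtain $t-2$ sets, which form a $K_t$ minor with $Z$ and $\{v\}$.

{\em Suppose that $a\ge3$ and $t\le9$.} Lemma~\ref{lem:dirac} gives $a=3$ and
$D=2t-5\ge11$, and then all vertices of $N\del S$ are single. Choose $S$ by
applying Lemma~\ref{lem:eleven} to eleven vertices of $N$ that include a stable
triple. This gives $q\ge6$.

{\em Suppose that $a\ge3$ and $t\ge10$.} Then $m\ge a+9$. If $a=3$, then
$R(3,4)=9$ gives two disjoint triangles of single vertices. If $a\ge5$, then there
are two disjoint edges. If $a=4$, it suffices to find a triangle, since the
remaining single vertices span an edge. Suppose that the single vertices are
triangle-free, and let $s\in S$. The single non-neighbors of $s$ have
$\alpha\le3$, so there are at most eight of them. Thus $s$ has at least five
single neighbors. These span an edge, and contracting $s$ creates a triangle.
\end{proof}

The same count shows that the constant $5$ may be replaced by any $c$ when $t$ is
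large in terms of $c$. With $k=t+d-c$ we need $q\ge2c-1-a$. This is trivial if
$a\ge2c-1$, and otherwise it follows from Ramsey's theorem.

\section{Neighborhoods with nine vertices}\label{sec:nine}

Call a vertex of a graph $N$ {\em light} if it has degree two in $N$. A light
vertex of a triangle has no neighbor outside that triangle.

\begin{theorem}\label{thm:nine}
Let $N$ be a graph on nine vertices with $\alpha(N)=3$ and no $K_4$ subgraph.
Suppose that there is no stable triple $S$ with a rich reduction of $N$ to
$V(N)-S$. Then $V(N)$ can be partitioned into three triangles so that either each
contains a light vertex, or two of them contain two light vertices each.
\end{theorem}

\begin{proof}
We say that a stable triple $S$ is rich if it has a rich reduction. Every vertex
outside a stable triple has a neighbor in it, and the non-neighbors of any vertex
induce a graph with $\alpha\le2$. Let $\delta$ be the minimum degree of $N$.

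\claim{1}{$\delta\le3$.}

Suppose that $\delta\ge4$. Choose a stable triple $S$ whose degree sum $\sigma$ is
minimum, and let $R=N\del S$.

If $S$ has no common neighbor, then, since $\sigma\ge12$, every vertex of $R$ has
exactly two neighbors in $S$. Let $r$ have minimum degree $\delta_R\ge2$ in $R$.
Contracting its two neighbors in $S$ into $r$ makes it adjacent to the rest of
$R$. Also $R\del r$ has at least $2\delta_R\ge4$ edges, so $S$ is rich.

Hence $S$ has a common neighbor $r$. Contracting $S$ into $r$ shows that $R\del r$
has at most three edges, so it contains a stable triple $S'$. The three vertices
outside $S\cup S'$ include $r$. Summing degrees gives
$2|E(N)|\ge2\sigma+8+d_N(r)$, and so $|E(R)|\ge4+d_N(r)/2$. But
$d_N(r)=3+d_R(r)\ge|E(R)|$, and hence $|E(R)|\ge8$. The neighbors of a vertex of
$S$ do not form a clique, so contracting it adds a ninth edge. This contradiction
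proves (1).

\claim{2}{$\delta\ne3$.}

Suppose that $\delta=3$. Let $x$ have degree three, let $Y=N(x)$, and let $M$ be
induced by the five non-neighbors of $x$. Since $\alpha(M)\le2$, it has at least
four edges. If $Y$ is stable, contracting $Y$ into $x$ shows that $Y$ is rich. So
$Y$ spans an edge, and contracting $x$ turns $Y$ into a triangle. We make this
contraction in all that follows.

It follows that $M$ has no nonadjacent pair such that a reduction of $M$ to the
other three vertices is a triangle. So $M$ is not a $5$-cycle, and hence it is
covered by a triangle $a_1a_2a_3$ and an edge $ee'$. No $a_i$ is adjacent to
exactly one of $e,e'$, since contracting it into that one would give a triangle.
At most one $a_i$ is adjacent to both, so we may assume that $a_2,a_3$ are
adjacent to neither. Each of $a_2,a_3,e,e'$ has a neighbor in $Y$. We show that
$\{x,a_2,e'\}$ is rich, possibly after exchanging $a_2$ with $a_3$ or $e$ with
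$e'$.

Suppose that $a_1$ is not adjacent to $e$. Then $a_1$ has a neighbor in $Y$, and
$e$ has two. With the triangle on $Y$, the edge $a_1a_3$ and an edge from $a_3$ to
$Y$, we have eight edges. A neighbor of $a_2$ in $Y$ is not adjacent to both $a_1$
and $a_3$, so contracting $a_2$ into it adds a ninth.

Thus $a_1$ is adjacent to $e$ and $e'$. Contract $a_2$ and $e'$ into neighbors
$y,y'\in Y$. Besides the triangle on $Y$ we have the edges $a_1a_3$, $a_1e$,
$ya_1$, $ya_3$, $y'a_1$, $y'e$. These make nine edges unless $y=y'$. So we may
assume that $y$ is the only neighbor in $Y$ of each of $a_2,a_3,e,e'$. The other
two vertices of $Y$ have degree at least three and $Y\cup\{x\}$ is not a clique,
so one of them is adjacent to $a_1$. This is a ninth edge, and (2) follows.

\claim{3}{$\delta=2$.}

Otherwise some vertex $x$ has seven non-neighbors, inducing a graph $M$. The
complement of $M$ is triangle-free, and it is not bipartite because $M$ has no
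$K_4$. So $M$ has an induced $5$-cycle or is the complement of a $7$-cycle. In each
case we contract two nonadjacent vertices of $M$ so that one of the other five is
adjacent to the remaining four, and these four span at least four edges. Together
with $x$ the two vertices then form a rich triple.

If $M$ is the complement of the cycle $0,1,\dots,6$, contract $0$ and $1$ into
$4$. Otherwise let $z_1z_2z_3z_4z_5$ be an induced cycle and let $m,u$ be the
other vertices, with $m$ adjacent to $z_1,z_2,z_3$. The vertex $u$ has three
consecutive neighbors on the cycle. By reflecting the cycle we may assume that one
of them is $z_2$ or $z_3$. Contract $z_1$ and $z_4$ into $z_5$. This proves (3).

\medskip
Let $x$ be light, with neighbors $y,z$, and let $M$ be induced by its six
non-neighbors. Contracting $x$ makes $y$ adjacent to $z$, so the conclusion of
Lemma~\ref{lem:six}(i) fails for $M$. Thus $M$ is covered by two triangles $A,B$.
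Moreover, in any such partition some $a_0\in A$ has no neighbor in $B$ and some
$b_0\in B$ has no neighbor in $A$.

\claim{4}{There are no nonadjacent $a\in A$ and $b\in B$ such that one of them is
adjacent to $y$ and the other to $z$.}

Otherwise contracting $a$ and $b$ into these neighbors gives two disjoint
triangles, and $\{x,a,b\}$ is rich.

\claim{5}{$y$ is adjacent to $z$.}

Suppose not. Since $\{y,z,a_0,b_0\}$ is not stable, we may assume that $y$ is
adjacent to $a_0$. By (4), $z$ has no neighbor in $B$. Choose $b\in B$ not
adjacent to $y$. If every vertex of $A$ is adjacent to $y$ or $z$, then
contracting $y,z$ into $x$ shows that $\{y,z,b\}$ is rich. So some $a\in A$ is
adjacent to neither. Since $\{y,z,a,b_0\}$ is not stable, $y$ is adjacent to
$b_0$. By (4), $z$ has no neighbor in $A$, contrary to (3). This proves (5).

\medskip
Let $C=\{x,y,z\}$, $A=\{a_0,a_1,a_2\}$ and $B=\{b_0,b_1,b_2\}$.

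\claim{6}{$A$ or $B$ contains a light vertex.}

Suppose not. Then $a_0$ and $b_0$ have neighbors in $\{y,z\}$. By (4) we may
assume that both are adjacent to $y$ and that $z$ has no neighbor in $A\cup B$.
Some vertex of $A$, say $a_1$, is not adjacent to $y$, and so it has a neighbor in
$B$, say $b_1$. If there is a second edge between $A$ and $B$, contracting
$a_0,b_0$ into $y$ shows that $\{x,a_0,b_0\}$ is rich. Otherwise $y$ is adjacent to
$a_2$ and $b_2$. Contract $a_1$ and $b_2$ into $b_1$. Then $y$ is adjacent to the
other five vertices, which span the edges $a_0a_2$, $b_1a_0$, $b_1a_2$, $b_1b_0$.
So $\{x,a_1,b_2\}$ is rich, proving (6).

\medskip
We may assume that $B$ contains a light vertex and $A$ does not. By the symmetry
between $B$ and $C$ it suffices to show that $C$ contains two light vertices.
The remark before (4), applied to a light vertex of $B$, shows that some vertex of
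$A$ has no neighbor in $C$. It has a neighbor in $B$, so we may assume that it is
$a_1$ and that the neighbor is $b_1$. We may also assume that $a_0$ is adjacent
to $y$.

Suppose that $z$ is not light. By (4) it is adjacent to $a_0$ or $a_2$.
Contracting $a_0$ into $a_2$ in the first case, or into $y$ in the second, makes
$\{a_2,y,z\}$ a triangle. Contracting $b_1$ into $a_1$ gives a second triangle. So
$\{x,a_0,b_1\}$ is rich, a contradiction.
\end{proof}

\section{Vertices of degree nine}\label{sec:deg}

From now on $G$ is a $7$-minimal graph with no $K_7$ minor. Our aim is to show
that no such graph exists. By Lemma~\ref{lem:dirac},
\begin{equation}\label{eq:dirac}
\alpha(N(v))\le d(v)-6\qquad\text{for every vertex } v.
\end{equation}
If $S\subseteq N(v)$ is stable of size $d(v)-6$, then in the coloring of
Lemma~\ref{lem:dirac} the other six neighbors of $v$ are single. By
Lemmas~\ref{lem:kempe} and~\ref{lem:rich}, $N(v)$ has no rich reduction to these
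six vertices.

\begin{lemma}\label{lem:nine}
$G$ has minimum degree at least nine.
\end{lemma}

\begin{proof}
No neighborhood is complete, since it has at least seven vertices. So by
\eqref{eq:dirac} a vertex $v$ of degree at most eight has $d(v)=8$ and
$\alpha(N(v))=2$. Now Lemma~\ref{lem:six}(ii) contradicts the remark above.
\end{proof}

Let $L$ be the set of vertices of degree nine that lie in no $K_5$ subgraph. For
$v\in L$ we have $\alpha(N(v))=3$, by \eqref{eq:dirac} and $R(3,4)=9$. We fix a
partition of $N(v)$ as in Theorem~\ref{thm:nine} and call its parts the
{\em triangles of $v$}.

\begin{lemma}\label{lem:light}
If $u,v\in L$ are adjacent, then $u$ is light in $N(v)$.
\end{lemma}

\begin{proof}
Suppose not. Let $Q_1,Q_2,Q_3$ be the triangles of $v$, where $u\in Q_1$ and $u$
has a neighbor $w\in Q_2$. Choose a light vertex in one of $Q_1,Q_3$ and a
non-neighbor of $w$ in the other. With $w$ they form a stable triple $S_v$. It does
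not contain $u$, and it contains two neighbors of $u$.

Next we find a stable triple $S_u\subseteq N(u)$ disjoint from $S_v\cup\{v\}$.
Every triangle of $u$ has a vertex outside $S_v\cup\{v\}$. A light vertex in a
triangle of $u$ that does not contain $v$ is not adjacent to $v$, and so is not in
$S_v$. If both of these triangles have light vertices, take them and add a vertex
of the third. Otherwise the triangle containing $v$ has two light vertices. These
are different from $v$, which is not light in $N(u)$. One of them is outside
$S_v$, and again we can choose two light vertices and add a third vertex.

Color $G\del\{u,v\}$ as in Lemma~\ref{lem:dirac}. The eight colored neighbors of
$v$ use at most six colors, so we can color $v$. Then $N(u)$ contains a
monochromatic triple and, disjoint from it, a monochromatic pair. So we can color
$u$ as well, a contradiction.
\end{proof}

\begin{lemma}\label{lem:triple}
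No two vertices of $L$ have three pairwise nonadjacent common neighbors.
\end{lemma}

\begin{proof}
Suppose that $v,w\in L$ and that $S\subseteq N(v)\cap N(w)$ is a stable triple. By
Lemma~\ref{lem:light}, $v$ and $w$ are not adjacent. Let $S'$ be a nonadjacent
pair in $N(w)-S$. Color $G\del\{v,w\}$ with $S$ and $S'$ monochromatic. Their
colors differ, because each vertex of $S'$ has a neighbor in $S$. At most six
colors appear on $N(w)$, so all seven appear on $N(v)$. Thus the six vertices of
$R=N(v)-S$ are single.

Call a pair of vertices of $R$ {\em unlinked} if no path of $G\del\{v,w\}$ in their
two colors joins them. For such a pair, exchanging the two colors on one component
frees a color for $v$. After the exchange all seven colors must therefore appear
on $N(w)$. Hence before it exactly six appeared, one of the two colors was absent,
and the other was repeated. When six colors appear on $N(w)$, only those of $S$ and
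$S'$ are repeated. So the two colors are the absent color and the color of $S'$.
It follows that at most one pair is unlinked.

The set $R$ is covered by three disjoint edges $aa',bb',cc'$. We may assume that
no pair other than $\{a,c\}$ is unlinked. Apply Theorem~\ref{thm:bip} to the
complete bipartite graph with sides $\{a,a',c\}$ and $\{b,b',c'\}$, using the
vertices of $G\del\{v,w\}$ whose colors appear on $R$. The sets
\[
B_a,\quad B_{a'},\quad B_b,\quad B_{b'},\quad B_c\cup B_{c'},\quad
S\cup\{w\},\quad\{v\}
\]
give a $K_7$ minor, a contradiction.
\end{proof}

By Lemma~\ref{lem:light}, the ends of an edge of $G[L]$ have exactly two common
neighbors, and the four vertices form a clique. We call this clique a {\em line}.
A line through $v\in L$ consists of $v$ and one of its triangles. So $v$ is in at
most three lines, and every triangle of $G[L]$ is contained in a line. A line is
{\em thin} if it has exactly two vertices in $L$, and {\em fat} otherwise.

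\begin{lemma}\label{lem:square}
$G[L]$ has no induced $4$-cycle whose four edges all lie in fat lines.
\end{lemma}

\begin{proof}
Let $v_1v_2v_3v_4$ be such a cycle, with indices modulo four. Let
$E_i=\{z_i,p_i\}$ be the set of common neighbors of $v_i$ and $v_{i+1}$, where
$z_i\in L$. The triangles of $v_i$ are $E_{i-1}\cup\{v_{i-1}\}$,
$E_i\cup\{v_{i+1}\}$ and a third one, $T_i$. Choose $t_i\in T_i$ not adjacent to
$p_{i-1}$. Since $z_i$ is light in $N(v_i)$, the set $S_i=\{z_i,p_{i-1},t_i\}$ is
stable. It is disjoint from the cycle.

The sets $S_i$ and $S_{i+1}$ could meet only in $E_i$, where they contain
different vertices. Suppose that some vertex lies in $S_i\cap S_{i+2}$. It is not
in $E_i$, for then it would also be in $E_{i+1}$. Likewise it is not in $E_{i-1}$.
So it is $t_i$. Then $\{v_{i-1},v_{i+1},t_i\}$ is a stable triple of common
neighbors of $v_i$ and $v_{i+2}$, contrary to Lemma~\ref{lem:triple}.

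Thus the sets $S_i$ are disjoint. Color $G$ minus the cycle as in
Lemma~\ref{lem:dirac}. The seven colored neighbors of each $v_i$ use at most five
colors. Since a $4$-cycle is $2$-choosable, the coloring extends to $G$, a
contradiction.
\end{proof}

\section{Contracting small cliques}\label{sec:count}

For a graph $H$ let $\rho(H)=|E(H)|-5|V(H)|$. Thus
$\rho(G)=\sum_v(d(v)-10)/2$. We will contract disjoint cliques of $G$ to obtain a
minor with $\rho\ge-14$. The {\em gain} of a clique $Q$ is
\[
g(Q)=\rho(G/Q)-\rho(G)
=5(|Q|-1)-\binom{|Q|}2-\sum_{z\notin Q}\max\{0,|N(z)\cap Q|-1\}.
\]
An edge that lies in exactly two triangles has gain $2$. A triangle of $G[L]$ has
gain $5$.

Let $Q,Q'$ be disjoint cliques, and consider the bipartite graph formed by the
edges between them and the ends of these edges. If it has $j\ge1$ components, let
$\kappa(Q,Q')=j-1$. If it is null, let $\kappa(Q,Q')=0$. Two edges from different
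components are opposite edges of an induced $4$-cycle of $G$.

\begin{lemma}\label{lem:gain}
Let $G^*$ be obtained by contracting each member of a family $\mathcal Q$ of
disjoint cliques. Then
\[
\rho(G^*)\ \ge\ \rho(G)+\sum_{Q\in\mathcal Q}g(Q)
-\sum_{\{Q,Q'\}\subseteq\mathcal Q}\kappa(Q,Q').
\]
\end{lemma}

\begin{proof}
The gains account exactly for all lost edges, except those between two members
$Q,Q'$. Suppose that the bipartite graph of $Q,Q'$ has $m\ge1$ edges, $n$ vertices
and $j$ components. Then $m-1$ of its edges are lost, while $g(Q)$ and $g(Q')$
together account for $2m-n$. The difference is $n-m-1\le j-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $t=7$]
It suffices to show that the graph $G$ of Section~\ref{sec:deg} does not exist. We
first choose disjoint cliques in $G[L]$, called {\em clusters}, in three steps.
\begin{itemize}
\item The {\em large} clusters form a maximal family of disjoint triangles of
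$G[L]$.
\item The {\em medium} clusters form a maximal family of disjoint edges of $G[L]$
that lie in fat lines and avoid the large clusters. A vertex of $L$ in no large or
medium cluster is {\em spare}.
\item The {\em small} clusters form a maximal family of disjoint edges that have
both ends spare and at least one end in no fat line.
\end{itemize}
By maximality, a fat line contains at most one spare vertex. The line of a medium
cluster contains no spare vertex, and it meets a large cluster. The line of a
small cluster is thin. Call a vertex of $L$ {\em exposed} if it is in no cluster
and in no fat line. Every neighbor in $L$ of an exposed vertex is in a cluster.

Let $I$ be the set of exposed vertices that have at most one neighbor in $L$ and
no neighbor in a large cluster. Then $I$ is stable.

\claim{1}{Every $x\in I$ has a neighbor $y(x)\notin L$ that is light in $N(x)$ and
has the following property. If $x$ has a neighbor $w$ in a cluster $\{w,w'\}$,
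then $y(x)$ is adjacent to $w$ or is not adjacent to $w'$.}

If $x$ has no neighbor in $L$, any light vertex will do. Otherwise let $w,w'$ be
as stated. If the triangle of $x$ containing $w$ has another light vertex, take
it. If not, then by Theorem~\ref{thm:nine} the other two triangles have light
vertices $y_1,y_2$. The set $\{w,y_1,y_2\}$ is stable, so by
Lemma~\ref{lem:triple} one of $y_1,y_2$ is not adjacent to $w'$. This proves (1).

\medskip
Let $Y=\{y(x):x\in I\}$. For each $y\in Y$ choose one $x\in I$ with $y(x)=y$, and
call $\{x,y\}$ a {\em link}. Let $\mathcal Q$ consist of all clusters and links.

\claim{2}{If $Q$ is a link and $Q'$ is a cluster, then $\kappa(Q,Q')=0$. If
$Q=\{x,y\}$ and $Q'=\{x',y'\}$ are links with $x,x'\in I$ and $\kappa(Q,Q')>0$,
then $\kappa(Q,Q')=1$ and $x'$ is adjacent to $y$.}

The first assertion follows from (1), and the second holds because $I$ is stable.

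\claim{3}{Let $Q,Q'$ be clusters, and choose one edge from each component of their
bipartite graph. At most one of the chosen edges lies in a fat line.}

Two such edges would lie in an induced $4$-cycle whose other two edges are in $Q$
and $Q'$. All four vertices would be in fat lines, so neither cluster would be
small. This contradicts Lemma~\ref{lem:square}, and proves (3).

\medskip
We now redistribute the right-hand side of Lemma~\ref{lem:gain}. Give each vertex
$v$ the charge $(d(v)-10)/2$. Give each cluster its gain and the charges of its
vertices; whatever these vertices later receive also goes to the cluster. Give the
gain of a link to its vertex in $Y$. For each pair $Q,Q'\in\mathcal Q$, subtract
$\kappa(Q,Q')/2$ from each of the two holders of the gains. Then make the following
payments.
\begin{itemize}
\item[(R1)] A spare vertex that lies in a fat line chooses one such line and two
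other vertices of $L$ in it. It receives $1/4$ from the cluster of each.
\item[(R2)] A medium cluster receives $1/2$ from a large cluster that meets its
line.
\item[(R3)] An exposed vertex with a neighbor in a large cluster receives $1/2$
from one such cluster. Any other exposed vertex not in $I$ chooses two neighbors
in $L$ and receives $1/4$ from the cluster of each.
\item[(R4)] Each $x\in I$ receives $1/2$ from $y(x)$.
\end{itemize}
Every vertex of $L$ that is in no cluster now has charge zero.

A {\em port} of a cluster $Q$ is a pair $(u,\ell)$, where $u\in Q$ and $\ell$ is a
line through $u$ that does not include $Q$. It is thin or fat according as $\ell$
is. Each vertex of $Q$ has at most two ports. A cluster makes each of its payments
through a port, namely the line joining it to the recipient, with one exception. A
large cluster may pay a total of $1/2$ to the fourth vertex of its own line.

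By (3) we can assign the cost $\kappa(Q,Q')/2$ to thin ports of $Q$ whose other
vertex of $L$ is in $Q'$, at most $1/2$ to each. No payment is made through such a
port.

\claim{4}{Every large cluster ends with nonnegative charge.}

It starts with $5-3/2$, and pays at most $1/2$ within its own line. It has at most
six ports. A thin port costs at most $1/2$. The line of a fat port contains at most
one medium cluster, at most one spare vertex, and not both. So a fat port also
costs at most $1/2$. This proves (4).

\claim{5}{Every medium or small cluster ends with nonnegative charge.}

Such a cluster $Q$ starts with $2-1=1$. It has at most four ports, and it pays at
most $1/4$ through each. Let $c$ be the number of clusters $Q'$ with
$\kappa(Q,Q')>0$; for these $\kappa(Q,Q')=1$. Each such $Q'$ meets the line of a
port at each vertex of $Q$, and at least one of these two ports is thin.

If some vertex of $Q$ has no fat port, then it has at most two neighbors in $L$
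outside the line of $Q$. Otherwise $Q$ has at most two thin ports. In both cases
$c\le2$. So the total cost is at most $c/2+(4-c)/4\le3/2$. This suffices if $Q$ is
medium or has a vertex in a fat line, since it then receives $1/2$ by (R2) or
(R1). Otherwise all its ports are thin, and each of the $c$ clusters occupies two
of them. The total cost is then at most $c/2+(4-2c)/4=1$. This proves (5).

\claim{6}{Every $y\in Y$ ends with charge at least
$(d(y)-6-|N(y)\cap I|)/2\ge0$.}

The vertex $y$ starts with $(d(y)-10)/2+2=(d(y)-6)/2$. It pays $1/2$ for each
$x\in I$ with $y(x)=y$. By (2) its other costs are at most $1/2$ for each neighbor
$x'\in I$ with $y(x')\ne y$. Since $I$ is stable, \eqref{eq:dirac} gives
$|N(y)\cap I|\le d(y)-6$. This proves (6).

\medskip
By Lemma~\ref{lem:nine}, negative charge now remains only on the set $X$ of
vertices of degree nine that lie in a $K_5$ subgraph. Each has charge at least
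$-1/2$.

\claim{7}{The total charge is at least $-14$.}

We may assume that $G$ has a $K_5$ subgraph. If every two such subgraphs share at
least three vertices, let $W$ be the vertex set of one of them, and let $j=3$.
Otherwise let $W$ be the union of two that share at most two vertices, and let
$j=|W|-6$. In both cases every $K_5$ subgraph has at least $j$ vertices in $W$. In
the second case this follows from Theorems~\ref{thm:conn} and~\ref{thm:three}. Let
each vertex of $W$ pay $1/(2j)$ to each of its neighbors in $X-W$. Then all charges
outside $W$ are nonnegative.

Let $w\in W$ have $p$ neighbors in $X-W$. It also has four neighbors in $W$, and
none of these $p+4$ vertices is in $I$. If $w\notin Y$, its charge is at least
\[
\frac{d(w)-10}2-\frac{d(w)-4}{2j}\ \ge\ -\frac12-\frac5{2j}.
\]
If $w\in Y$, then by (6) its charge is at least
$\max\{0,p-2\}/2-p/(2j)\ge-1/j$, which is larger. So the total is at least
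$-|W|(1/2+5/(2j))$. For $(|W|,j)=(5,3)$, $(8,2)$, $(9,3)$, $(10,4)$ this equals
$-20/3$, $-14$, $-12$, $-45/4$, respectively. This proves (7).

\medskip
By (7) and Lemma~\ref{lem:gain}, the minor $G^*$ obtained by contracting
$\mathcal Q$ has $\rho(G^*)\ge-14$. By Lemma~\ref{lem:nine} and
Theorem~\ref{thm:edges}, $G$ has at least $30$ vertices, and so $G^*$ has at least
ten. Theorem~\ref{thm:edges} now gives a $K_7$ minor in $G^*$, a contradiction.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AG} B.~Albar and D.~Gon\c calves, On triangles in $K_r$-minor free
graphs, arXiv:1304.5468.

\bibitem{Dir} G.~A.~Dirac, Trennende Knotenpunktmengen und Reduzibilit\"at
abstrakter Graphen mit Anwendung auf das Vierfarbenproblem, {\it J. Reine Angew.
Math.} 204 (1960), 116--131.

\bibitem{Erg} C.~Erginsoy, Every graph with no $K_7^-$ minor is six-colourable,
arXiv:2612.04223.

\bibitem{Had} H.~Hadwiger, \"Uber eine Klassifikation der Streckenkomplexe,
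{\it Vierteljschr. Naturforsch. Ges. Z\"urich} 88 (1943), 133--142.

\bibitem{Jor} L.~K.~J\o rgensen, Contractions to $K_8$, {\it J. Graph Theory} 18
(1994), 431--448.

\bibitem{KLNZ} K.~Kawarabayashi, R.~Luo, J.~Niu and C.-Q.~Zhang, On the structure
of $k$-connected graphs without $K_k$-minor, {\it European J. Combin.} 26 (2005),
293--308.

\bibitem{KNTW} K.~Kawarabayashi, S.~Norin, R.~Thomas and P.~Wollan, $K_6$ minors
in large $6$-connected graphs, arXiv:1203.2192.

\bibitem{KS} K.~Kawarabayashi and A.~Simon, Every graph with no $K_7^-$ minor is
$6$-colorable, arXiv:2612.03262.

\bibitem{KT} K.~Kawarabayashi and B.~Toft, Any $7$-chromatic graph has $K_7$ or
$K_{4,4}$ as a minor, {\it Combinatorica} 25 (2005), 327--353.

\bibitem{KM} M.~Kriesell and S.~Mohr, Kempe chains and rooted minors,
arXiv:1911.09998.

\bibitem{KPR} A.~K\"undgen, M.~J.~Pelsmajer and R.~Ramamurthi, Finding minors in
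graphs with a given path structure, {\it J. Graph Theory} 79 (2015), 30--47.

\bibitem{Mad} W.~Mader, Homomorphies\"atze f\"ur Graphen, {\it Math. Ann.} 178
(1968), 154--168.

\bibitem{MadCon} W.~Mader, \"Uber trennende Eckenmengen in homomorphiekritischen
Graphen, {\it Math. Ann.} 175 (1968), 243--252.

\bibitem{NS} S.~Norin and R.~Steiner, preprint on the linear Hadwiger conjecture,
2026.

\bibitem{OAI} OpenAI, A counterexample to Hadwiger's conjecture, preprint, 2026.

\bibitem{Oxl} J.~Oxley, {\it Matroid Theory}, 2nd ed., Oxford University Press,
2011.

\bibitem{RST} N.~Robertson, P.~Seymour and R.~Thomas, Hadwiger's conjecture for
$K_6$-free graphs, {\it Combinatorica} 13 (1993), 279--361.

\bibitem{RS} M.~Rolek and Z.-X.~Song, Coloring graphs with forbidden minors,
arXiv:1606.05507.

\bibitem{RST7} M.~Rolek, Z.-X.~Song and R.~Thomas, Properties of
$8$-contraction-critical graphs with no $K_7$ minor, arXiv:2208.07335.

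\bibitem{Song} Z.-X.~Song, {\it Extremal functions for contractions of graphs},
Ph.D. thesis, Georgia Institute of Technology, 2004.

\bibitem{ST} Z.-X.~Song and R.~Thomas, The extremal function for $K_9$ minors,
{\it J. Combin. Theory Ser. B} 96 (2006), 240--252.

\bibitem{Zhu} D.~Zhu, {\it The extremal function for $K_{10}$ minors}, Ph.D.
thesis, Georgia Institute of Technology, 2021.

\bibitem{Seven} Large seven-connected graphs with no $K_7$ minor are two-apex,
arXiv:2612.07532.

\end{thebibliography}
\end{document}
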